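\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\al}{\alpha}
\newcommand{\gm}{\gamma}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\sg}{\sigma}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Th}{\Theta}
\newcommand{\Lm}{\Lambda}
\newcommand{\bone}{\mathbf{1}}
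\newcommand{\nab}{\nabla}
\newcommand{\de}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}

\title{Regularity of perimeter minimizers\\ on the Wiener space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The boundary of a perimeter minimizer in Euclidean space is smooth outside a set of codimension eight. We prove that the same is true in an abstract Wiener space. The boundary of a set that locally minimizes the Gaussian perimeter, possibly with a smooth volume term, is a $C^\infty$ hypersurface in the Cameron--Martin directions outside a set whose $k$-codimensional Hausdorff--Gauss measure vanishes for every $k<8$. The number eight is optimal. The main step is an estimate for the Gaussian volume of the region near which a minimizer in $\R^N$ is singular or strongly curved, with a constant independent of $N$. It is obtained by an entropy argument that takes the place of dimension reduction.
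\end{abstract}

\section{Introduction}
A set $A$ of locally finite perimeter in an open set $U\subset\R^N$ is called a \emph{perimeter minimizer} if no modification on a compact subset of $U$ lowers its perimeter. Sets of finite perimeter were introduced so that such minimizers exist, and the notion is justified by the fact that the minimizers are bounded by classical hypersurfaces. The following theorem is due mainly to De Giorgi, Simons and Federer; see \cite{Gi,Ma}.

\begin{thm}[Regularity theorem]\label{th:classical}
After a modification of $A$ on a null set, the boundary of a perimeter minimizer is a smooth hypersurface in $U$ outside a relatively closed set of Hausdorff dimension at most $N-8$.
\end{thm}

Cheeger and Naber \cite{CN} showed further that the $r$-neighborhood of the singular set has locally volume $O(r^k)$ for every $k<8$, and Naber and Valtorta \cite{NV} reached $k=8$. These results rest on density bounds for balls, compactness and covering arguments, and their constants depend on $N$.

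On an abstract Wiener space $(E,H,\mu)$, sets of finite perimeter were introduced by Fukushima and Hino \cite{Fu,FH}; see also \cite{AMMP}. Hino \cite{Hi} identified the perimeter measure with the Hausdorff--Gauss measure of Feyel and de La Pradelle \cite{FL} on a measure-theoretic boundary. He asked whether this boundary has a differentiable structure for which the vector field in the integration by parts formula is the normal \cite[Problem~4.3]{Hi}. For an arbitrary set of finite perimeter only a measure-theoretic answer can be expected. Results of that kind include the covering by Sobolev graphs in \cite{AMP} and the density and blow-up theorems in \cite{AF,AFR}. For minimizers one hopes for true smoothness. Their existence is easy to prove (see section~4), but we know of no counterpart of Theorem~\ref{th:classical}, even one asserting regularity only almost everywhere.

In this article we prove such a counterpart, with the optimal codimension (Theorem~\ref{th:main}). A minimizer on $E$ is approximated by minimizers in $\R^N$ with $N\to\infty$, and the estimate of Cheeger and Naber is proved for the Gaussian measure with a constant independent of $N$ (Theorem~\ref{th:finite}). The main difficulty is that there is no compactness as $N\to\infty$, so that dimension reduction is unavailable. We instead start the Ornstein--Uhlenbeck process from the set of almost singular points. If this set is larger than a set of codimension $k<8$, the decay of the entropy forces the conditional covariance of the starting point, at a suitable scale, to degenerate in at most seven directions. The monotonicity formula then confines the normal of the minimizer to those directions. We can therefore average over all the others and reach a contradiction in $\R^7$.

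We use several known ideas. The Gaussian density and its localization come from Huisken \cite{Hu} and Ecker \cite{Ec}, and its differential inequalities are close to computations of Hamilton \cite{Ha} and of Colding and Minicozzi \cite{CM}. The auxiliary curvature estimate follows the scheme of White \cite{Wh}, with an integration by parts in place of his compactness argument. We also need a density gap for minimizing cones that is uniform in $N$. Sharp results of this kind are found in \cite{IW} for topologically nontrivial cones and in the preprint \cite{SY}; we include a short proof of the weak form that we use. Regularity in an infinite-dimensional ambient space was studied by Ambrosio, De Lellis and Schmidt \cite{ADS}. Their surfaces have finite dimension and their estimates depend on it, whereas ours have infinite dimension.

Section~2 contains the definitions and the statements, and section~3 the proofs. In section~4 we discuss existence and show that codimension eight is attained.

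\section{Framework and main results}
Let $(E,H,\mu)$ be an infinite-dimensional abstract Wiener space, with $E^*\subset H\subset E$. We write $\|\cdot\|$ for the norm of $E$, and $|\cdot|$ for Hilbert and Hilbert--Schmidt norms. Fix a complete orthonormal system $\{l_i\}\subset E^*$ of $H$. Let $F_m$ be the span of $l_1,\dots,l_m$, let $\pi_m\colon E\to F_m$ be the canonical projection, and let $\tilde F_m$ be its kernel. Then $\mu$ is the product of Gaussian measures on $F_m$ and $\tilde F_m$. For $B\subset E$ and $y\in\tilde F_m$, the set $\{x\in F_m\mid x+y\in B\}$ is called a section of $B$. Put
\[
\al_t=e^{-t},\qquad v_t=1-e^{-2t},\qquad c_t=\sqrt{2\pi v_t}.
\]
The Ornstein--Uhlenbeck semigroup is defined at every point, for bounded Borel $f$, by
\[
T_tf(z)=\int_E f(\al_tz+\sqrt{v_t}\,y)\,\mu(dy).
\]
Its generator is $L=-\nab^*\nab$, where $\nab$ is the $H$-derivative. We refer to \cite{Bo,BGL} for its standard properties.

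The total variation $V_E(f)$ of a bounded function $f$ is the supremum of $\int f\,\nab^*G\,d\mu$ over smooth cylindrical vector fields with $|G|\le1$. We write $V_E(A)=V_E(\bone_A)$. The functional $V_E$ is weakly lower semicontinuous in $L^2$, does not increase under conditioning on $\pi_m$, and satisfies the coarea formula $V_E(f)=\int_\R V_E(\{f>s\})\,ds$ \cite{Fu,FH,AMMP}. If $V_E(A)<\infty$, there are a finite measure $\|A\|_E$ and a unit vector field $\sg_A$ such that $\int_A\nab^*G\,d\mu=\int\langle G,\sg_A\rangle\,d\|A\|_E$.

For $k>0$, let $\rho^k$ be the $k$-codimensional Hausdorff--Gauss measure \cite{FL,Hi}. It is obtained by measuring the sections with the $(m-k)$-dimensional spherical Hausdorff measure weighted by the Gaussian density, integrating over $\tilde F_m$, and taking the increasing limit in $m$. In particular, $\rho^k(B)=0$ if and only if, for all $m>k$, almost every section of $B$ is $\cH^{m-k}$-null. By \cite[Theorem~2.11]{Hi}, for a Borel set $A$ of finite perimeter,
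\begin{equation}\label{eq:hino}
\|A\|_E=\rho^1|_{\de_\star A}.
\end{equation}
Here $z\in\de_\star A$ means that, for all large $m$, the set $A\cap(z+F_m)$ has neither Lebesgue density $0$ nor density $1$ at $z$.

Let $\cG$ be the set of Malliavin smooth functions $g$ such that $g$, $Lg$ and each $|\nab^ig|$ are essentially bounded. It contains the constants, and the case $g=0$ is the principal one. Define
\[
\cE(B)=V_E(B)-\int_Bg\,d\mu .
\]
\begin{defn}
A Borel set $A$ of finite perimeter is a \emph{local minimizer} of $\cE$ in an open set $\Om\subset E$ if every point of $\Om$ is the center of an open ball $O\subset\Om$ of $E$ such that $\cE(A)\le\cE(B)$ whenever $A\triangle B\subset O$.
\end{defn}

Since $A$ is given only up to a null set, we have to say what its boundary is. Let $H_0$ be the set of finite rational combinations of the $l_i$, and put
\[
d^0_A(z)=1\wedge\inf\{|h|\mid h\in H_0,\ z+h\in A\},\qquad d_A=\limsup_{n\to\infty}T_{1/n}d^0_A .
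\]
Then $d_A=d_A^0$ a.e., by the almost everywhere convergence of the semigroup. The function $h\mapsto T_td^0_A(z+h)$ is continuous on $H$ by the Cameron--Martin formula, and is $1$-Lipschitz on $e^tH_0$. Hence $|d_A(z+h)-d_A(z)|\le|h|$ for all $z\in E$ and $h\in H$.

\begin{defn}
The \emph{interior}, \emph{exterior} and \emph{boundary} of $A$ along $H$ are the Borel sets
\[
A_+=\{d_{E\setminus A}>0\},\qquad A_-=\{d_A>0\},\qquad \de_HA=E\setminus(A_+\cup A_-).
\]
\end{defn}
A change of $A$ on a null set changes these sets only within an $H$-invariant null set, which is negligible for every $\rho^k$.

\begin{defn}\label{def:regular}
A point $z\in\de_HA$ is \emph{regular} if there are a unit vector $e\in H$, a number $r>0$ and a function $u\colon\{h\in e^\perp\mid |h|<r\}\to(-r,r)$ with the following properties. The function $u$ is $C^\infty$ in the Fr\'echet sense, and each of its derivatives is bounded in Hilbert--Schmidt norm. For $h$ in its domain and $|a|<r$, the point $z+h+ae$ lies in $A_+$ if and only if $a>u(h)$, and in $A_-$ if and only if $a<u(h)$. The unit vector in the direction of $e-\nab u(0)$ is the \emph{inner normal} at $z$.
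\end{defn}

Our main result is the following.

\begin{thm}\label{th:main}
Let $g\in\cG$ and let $A$ be a local minimizer of $\cE$ in an open set $\Om\subset E$. Then there is a Borel set $\Sigma\subset\Om$ such that the following hold.
\begin{enumerate}
\item Every point of $(\Om\cap\de_HA)\setminus\Sigma$ is regular.
\item $\rho^k(\Sigma)=0$ for every $k\in(0,8)$. Moreover, each point of $\Om$ has a neighborhood $U$ such that, for every $k<8$, the set of points within $H$-distance $r$ of a nonregular point of $U\cap\de_HA$ has outer $\mu$-measure $O(r^k)$ as $r\to0$.
\item In $\Om$, we have $A=A_+$ up to a $\mu$-null set and $\|A\|_E=\rho^1|_{\de_HA}$, and $\sg_A$ is the inner normal $\|A\|_E$-a.e.
\end{enumerate}
\end{thm}

Claim (ii) fails for $\rho^8$; see Proposition~\ref{prop:sharp}. We next state the underlying finite-dimensional estimate. Let $\gm$ be the standard Gaussian measure on $\R^N$ and let $P_\gm$ be the Gaussian perimeter.

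\begin{defn}
Let $N\ge8$ and $\Lm\ge1$. A triple $(A,g,\ph)$, with $A\subset\R^N$ of finite Gaussian perimeter and $g,\ph\in C^\infty(\R^N)$, is \emph{$\Lm$-admissible} if
\[
|g|+|\nab g|+|\nab^2g|+|Lg|\le\Lm,\qquad |\nab\ph|+|\nab^2\ph|+|L\ph|\le\Lm,
\]
the set $\{\ph\ge-1\}$ is compact, and $A$ minimizes $P_\gm(B)-\int_Bg\,d\gm$ with respect to modifications on compact subsets of $\{\ph>-2\}$.
\end{defn}

For such a triple, $\nu$ denotes the Gaussian perimeter measure of $A$ and $M$ its support in $\{\ph>-2\}$. Theorem~\ref{th:classical} remains valid in the presence of a smooth weight and a smooth volume term \cite{Ma,Ta}. We may thus assume that, in $\{\ph>-2\}$, the set $A$ is open and has boundary $M$. At each point of $M$ the density exists and is at least one, and the tangent cones are perimeter minimizers. If one of them is a half-space, then $M$ is smooth near that point. On the smooth part, $\sg$ denotes the inner normal, $D$ the tangential gradient, and $S=D\sg$ the shape operator.

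\begin{thm}\label{th:finite}
For $k\in(0,8)$ and $\Lm\ge1$ there is a constant $C$, independent of $N$, such that every $\Lm$-admissible triple satisfies, for all $r>0$,
\[
\gm\left\{x\ \middle|\ \begin{array}{l}\ph(x)\ge3,\text{ and }B(x,r)\text{ contains a point of $M$}\\ \text{that is singular or has }|S|>1/r\end{array}\right\}\le Cr^k .
\]
\end{thm}

\section{Proof}
No constant in this section depends on $N$. We put $n=N-1$, and we fix a nondecreasing $C^2$ function $\chi\colon\R\to[0,1]$ with $\chi(s)=(s\vee0)^3$ for $s\le1/2$ and $\chi(s)=1$ for $s\ge1$.

We begin with some identities. To allow for rescaling, we consider the weight $e^{-\ka|y|^2/2}$ with $\ka\in[0,1]$; admissible triples have $\ka=1$. The Euler--Lagrange equation and its weak form are
\begin{equation}\label{eq:EL}
\tr S=\ka\,y\cdot\sg-g,\qquad \int\bigl(\dv_MX-(\ka\,y\cdot\sg-g)X\cdot\sg\bigr)=0 .
\end{equation}
Until the end of the proof of Proposition~\ref{prop:eps}, integrals with no measure indicated are taken over $M$ with respect to $\cH^n(dy)$. For tangent fields put $\dv_\ka X=\dv_MX-\ka\,y\cdot X$, and let $\cL=\dv_\ka D$. For a function $f$ on $\R^N$,
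\[
\cL f=\Delta f-\ka\,y\cdot\nab f-\nab^2f(\sg,\sg)+g\,\sg\cdot\nab f .
\]
The Codazzi equation, Simons' identity \cite{Si} and \eqref{eq:EL} give
\begin{gather}
\dv_\ka S=-Dg,\qquad \cL\sg=-|S|^2\sg-Dg,\label{eq:codazzi}\\
\tfrac12\cL|S|^2=|\nab^MS|^2+(\ka-|S|^2)|S|^2-g\tr S^3-\langle\Hess_Mg,S\rangle,\label{eq:simons}
\end{gather}
where $\nab^M$ is the covariant derivative. Let $\al=e^{-\ka t}$ and $v=(1-\al^2)/\ka$, with $v=2t$ if $\ka=0$. Define
\[
K=K_t(x,y)=(2\pi v)^{-n/2}\exp\Bigl(-\frac{|y-\al x|^2}{2v}\Bigr),\qquad Z=Z_t(x,y)=\frac\al v(x-\al y).
\]
Then $\nab_yK=K(Z-\ka y)=-\al^{-1}\nab_xK$, and differentiation gives
\[
\de_tK=\dv_M(KZ)-\ka(y\cdot\sg)KZ\cdot\sg+K(Z\cdot\sg)^2 .
\]
Thus \eqref{eq:EL} implies, for compactly supported tangent fields $X$ and functions $\eta=\eta_t(y)$ on the smooth part of $M$,
\begin{gather}
\int KZ\cdot X=-\int K\dv_\ka X,\label{eq:ibp}\\
\frac d{dt}\int\eta K=\int K\Bigl[\de_t\eta+\cL\eta+\eta\bigl((Z\cdot\sg)^2-gZ\cdot\sg\bigr)\Bigr].\label{eq:mono}
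\end{gather}
For an admissible triple, \eqref{eq:mono} holds for every $\eta\in C_c^2(\{\ph>-2\})$ regardless of singularities: apply the weak form of \eqref{eq:EL} to $\eta KZ$ and to $K\nab\eta$.

Let $(A,g,\ph)$ be $\Lm$-admissible. Put $\eta_t=e^{C_0t}\chi(\ph+C_0t)$ for $0<t\le t_0:=1/C_0$. We have $|\cL\ph|\le3\Lm^2$ and $\chi''-\chi'^2/(2\chi)\ge-C\chi$. Hence we can fix $C_0=C_0(\Lm)\ge1$ so that
\begin{equation}\label{eq:eta}
\de_t\eta\ge\Lm^2\eta,\qquad \de_t\eta+\cL\eta\ge\frac{|D\eta|^2}{2\eta}+\Lm^2\eta,
\end{equation}
with $0/0=0$. Let $p_t$ be the symmetric kernel of $T_t$ with respect to $\gm$, and let $T_t$ act on measures through this kernel. Note that $Z_t=\nab_y\log p_t$. The \emph{Gaussian density} is
\[
\Th(x,t)=\int\eta_tK_t(x,\cdot)=c_t\,T_t(\eta_t\nu)(x),\qquad x\in\R^N,\ 0<t\le t_0 .
\]
If $x\in M$ and $\ph(x)\ge1$, then $\Th(x,0+)$ is the density of $M$ at $x$.

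\begin{lem}\label{lem:theta}
We have $\de_t\Th\ge\frac12\int\eta K(Z\cdot\sg)^2$, and
\begin{equation}\label{eq:harnack}
\Th(x',s)\le\Th(x,t)\exp\frac{|x-x'|^2}{t-s}\qquad(s<t).
\end{equation}
For $\eps\in(0,1)$ and $t\le t_0$, there is a $C^2$ function $\zeta_{t,\eps}\colon\R^N\to[0,1]$ that equals $1$ where $\Th(\cdot,t)\le1+\eps$ and $0$ where $\Th(\cdot,t/2)\ge1+2\eps$. It satisfies $|\nab\zeta_{t,\eps}|^2\le C(\eps)/t$ on $\R^N$ and $\cL\zeta_{t,\eps}\ge-C(\eps)/t$ on the smooth part of $M$.
\end{lem}
\begin{proof}
From \eqref{eq:mono} and \eqref{eq:eta},
\[
\de_t\Th\ge\frac12\int K\Bigl(\frac{|D\eta|^2}\eta+\eta g^2+\eta(Z\cdot\sg)^2\Bigr).
\]
Applying \eqref{eq:EL} to $\eta K$ times a constant vector gives $\nab\Th=\al\int K\bigl(D\eta+\eta(g-Z\cdot\sg)\sg\bigr)$. Therefore
\begin{equation}\label{eq:liyau}
|\nab\Th|^2\le4\Th\,\de_t\Th,
\end{equation}
and integration of $\log\Th$ along a segment in space-time gives \eqref{eq:harnack}.

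At a smooth point $x$, put $a=\al(y-\al x)\cdot\sg(x)/v$. Then $(\de_t-\cL_x)K=K(a^2-g(x)a)\ge-\Lm^2K/4$. Together with \eqref{eq:eta}, this gives $\cL\Th\le\de_t\Th$. Now let $\psi(a)=\chi(2-(a-1)/\eps)$ and
\[
\zeta_{t,\eps}(x)=\frac2t\int_{t/2}^t\psi(\Th(x,s))\,ds .
\]
Since $\psi'\le0$, both $|\nab\zeta_{t,\eps}|^2$ and $-\cL\zeta_{t,\eps}$ are, by \eqref{eq:liyau}, at most
\[
\frac{C(\eps)}t\int_{t/2}^t\bone_{\{\Th\le3\}}\de_s\Th\,ds\le\frac{3C(\eps)}t.\qedhere
\]
\end{proof}

The next lemma shows that curvature at one point produces a definite increase of the density.

\begin{lem}\label{lem:drop}
For $\Gamma\ge1$ there is $\eps_1(\Gamma)>0$ with the following property. Let $M$ be a smooth hypersurface, not necessarily complete, that satisfies \eqref{eq:EL}. Let $x\in M$ and $\zeta\in C_c^2(M)$ satisfy $0\le\zeta\le1$ and $\zeta(x)=|S(x)|=1$. Denote integration over $\supp\zeta$ by $\int_*$. Suppose that
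\[
|D\zeta|,\ -\cL\zeta,\ |S|,\ |g|,\ |Dg|,\ |\Hess_Mg|,\ |\cL g|\le\Gamma\quad\text{on }\supp\zeta,
\]
and that $\int_*K_t(x,\cdot)\le\Gamma$ for $t\le1$. Then $\int_0^1\int_*K(Z\cdot\sg)^2\,dt\ge\eps_1(\Gamma)$.
\end{lem}
\begin{proof}
Constants depend only on $\Gamma$, and $t\le1$. Write $x-\al y=q+u\sg$ with $q$ tangent. Put $\beta=v/\al\in[2t,3t]$, so that $\beta Z=q+u\sg$. We have $Du=Sq$ and $\nab^Mq=-\al I-uS$. By \eqref{eq:EL} and \eqref{eq:codazzi},
\begin{align}
(\de_t+\cL)u&=\al g-q\cdot Dg-|S|^2u,\label{eq:u}\\
\dv_\ka(S^2q)&=-Dg\cdot Du+\tfrac12q\cdot D|S|^2-\al|S|^2-u\tr S^3 .\label{eq:S2q}
\end{align}
The length of $q$ is typically of order $\sqrt{Nt}$, so each occurrence of $q$ will be removed by \eqref{eq:ibp}.

Let $Q(t)=\int\zeta^2u^2K$. By \eqref{eq:mono}, \eqref{eq:u} and Young's inequality,
\[
Q'\ge\frac32\int\zeta^2|Du|^2K-C\int_*(|u|+u^2)K-2\int\zeta^2u\,(q\cdot Dg)K .
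\]
The last term equals $2\beta\int K\dv_\ka(\zeta^2uDg)\ge-Ct\int_*(|u|+\zeta^2|Du|)K$. Hence
\begin{equation}\label{eq:Q}
Q'\ge\int\zeta^2|Du|^2K-C\int_*(|u|+u^2)K-Ct^2 .
\end{equation}
Next, $\zeta^2|Du|^2=q\cdot\zeta^2S^2q$. We apply \eqref{eq:ibp} and \eqref{eq:S2q}, and then \eqref{eq:ibp} once more to the term $q\cdot D|S|^2$. This gives
\[
\int\zeta^2|Du|^2K\ge v\int\zeta^2|S|^2K+\frac{\beta^2}2\int K\dv_\ka(\zeta^2D|S|^2)-Ct\int_*(\zeta|Du|+|u|)K .
\]
By \eqref{eq:simons}, both $\dv_\ka(\zeta^2D|S|^2)$ and $\cL(\zeta^2|S|^2)$ are at least $-C$, since $\zeta^2|\nab^MS|^2$ absorbs the cross terms. In particular, \eqref{eq:mono} gives $\int\zeta^2|S|^2K\ge1-Ct$. Since $v\ge t/2$, we obtain
\[
\int\zeta^2|Du|^2K\ge\frac t4-Ct^2-C\int_*|u|K .
\]
Suppose that the double integral in the statement equals $\eps\le1$. Then $\int_0^1\int_*u^2K\,dt\le9\eps$, and \eqref{eq:Q} yields $Q(t)\ge t^2/8-Ct^3-C\sqrt\eps$. Integration over $(0,T)$, for a small $T=T(\Gamma)$, gives $9\eps\ge T^3/48-C\sqrt\eps$. This bounds $\eps$ from below.
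\end{proof}

\begin{lem}[cf.\ \cite{IW,SY}]\label{lem:gap}
There is $\eps_2\in(0,1)$ such that, in every dimension, a perimeter minimizing cone with nonempty boundary and density $\theta<1+\eps_2$ at the vertex is a half-space.
\end{lem}
\begin{proof}
For $N\le7$ this holds by \cite{Si}. We argue by induction on $N$. Tangent cones at points other than the vertex split off a line and have density at most $\theta$. Hence the boundary $M$ is smooth outside $0$. If it is not a hyperplane, the pinching theorem of \cite{Si} for its link says that $\max|y|^2|S(y)|^2\ge N-2$. By homogeneity, the maximum is attained at a point $x$ with $|S(x)|=1$. Then $|x|\ge1$, and $|S|\le2$ on $\{|y|\ge|x|/2\}$.

Formula \eqref{eq:mono} with $\ka=g=0$ and $\eta=1$, which is justified by the polynomial volume growth, gives $\int K_t\le\theta$ and $\int_0^\infty\int K(Z\cdot\sg)^2dt=\theta-1$. Since $\Delta_M|y|\ge0$, Lemma~\ref{lem:drop} applies, with an absolute $\Gamma$, to $\zeta=\chi(2|y|/|x|-1)\chi(2-|y|/R)$ for sufficiently large $R$. Thus $\theta-1\ge\eps_1(\Gamma)$, which is impossible if $\eps_2\le\eps_1(\Gamma)$.
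\end{proof}

Fix $\eps_0>0$ smaller than $\eps_1(2)/4$, $\eps_2/2$ and $10^{-3}$.

\begin{prop}\label{prop:eps}
Let $(A,g,\ph)$ be $\Lm$-admissible. Suppose that $x\in M$, $\ph(x)\ge2$, $t\le t_0$ and $\Th(x,t)\le1+\eps_0$. Then $M$ is smooth near $x$, and the following hold.
\begin{enumerate}
\item $|D^i\sg(x)|\le C_it^{-i/2}$ for all $i\ge1$. The constant $C_i$ depends only on $i$, $\Lm$ and bounds for $|\nab^lg|$, $l\le i+1$.
\item There is a rational $\dl=\dl(\Lm)\in(0,1)$ such that, for $s=\dl t$,
\[
|c_se^s\nab T_s(\eta_s\bone_A)(x)-\sg(x)|\le1/8 .
\]
\end{enumerate}
\end{prop}
\begin{proof}
Let $\zeta=\chi(\ph-1)\zeta_{t,\eps_0}$. Then $\zeta(x)=1$. On $M\cap\supp\zeta$ we have $\ph\ge1$ and $\Th(\cdot,t/2)\le1+2\eps_0$. By Lemma~\ref{lem:gap}, this compact set lies in the smooth part. Also, $|D\zeta|^2\le C/t$ and $\cL\zeta\ge-C/t$. We claim that
\begin{equation}\label{eq:curv}
\zeta|S|\le C_1t^{-1/2}
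\end{equation}
for a large $C_1=C_1(\Lm)$. Suppose not. Let $y_0$ be a maximum point of $\zeta|S|$, and put $r=1/|S(y_0)|$, so that $C_1^2r^2<\zeta(y_0)^2t$. The function $\tilde\zeta=\chi(2\zeta/\zeta(y_0)-1)$ satisfies $|D\tilde\zeta|^2\le C(C_1r)^{-2}$ and $\cL\tilde\zeta\ge-C(C_1r)^{-2}$, and $|S|\le2/r$ on its support. Dilate by $1/r$. This replaces $\ka$ by $r^2$ and multiplies $g$, $Dg$, $\Hess_Mg$, $\cL g$ by $r$, $r^2$, $r^3$, $r^3$, respectively. Before the dilation, $|\Hess_Mg|\le\Lm(1+|S|)$ and $|\cL g|\le3\Lm^2$. Hence, for large $C_1$, Lemma~\ref{lem:drop} applies at $y_0$ with $\Gamma=2$. By Lemma~\ref{lem:theta},
\[
\eps_1(2)\le2(\Th(y_0,r^2)-1)\le4\eps_0,
\]
a contradiction. This proves (i) for $i=1$.

For higher derivatives we use the method of Shi \cite{Sh}. Rescale so that $t=1$, and let $\cL$ and $D$ act componentwise on functions with values in tensor powers of $\R^N$. The Bochner formula and the Gauss equation give, for a scalar function $f$,
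\[
\cL Df=D\cL f+(\ka-gS-2S^2)Df+\bigl(Dg\cdot Df-2\langle S,D^2f\rangle\bigr)\sg .
\]
Starting from \eqref{eq:codazzi}, and using $Dg=\nab g-(\sg\cdot\nab g)\sg$, we see by induction that $\cL D^j\sg$ is a universal finite sum of contracted products. The factors are $\ka$, tensors $\nab^lg$ with $l\le j+1$, and tensors $D^a\sg$ with $a\le j+1$ whose orders $a$ add up to at most $j+2$. No factor is contracted with itself, so the norm of each term is at most the product of the norms of its factors.

Put $\zeta_1=\zeta$ and $\zeta_{i+1}=\chi(2\zeta_i-1)$. Suppose that $\zeta_a|D^a\sg|\le C$ for $1\le a\le i$, and write $b_a=|D^a\sg|$. On $\supp\zeta_{i+1}$ the functions $b_1,\dots,b_i$ are bounded, and so
\[
|\cL D^i\sg|\le C(1+b_{i+1}),\qquad |\cL D^{i+1}\sg|\le C(1+b_{i+1}^2+b_{i+2}).
\]
Let $G=(C'+b_i^2)b_{i+1}^2$, where the constant $C'$ exceeds $1+16b_i^2$ on this set. Then
\[
\cL G\ge2b_{i+1}^4+2C'b_{i+2}^2-8b_ib_{i+1}^2b_{i+2}-C(1+b_{i+1}^3+b_{i+1}b_{i+2})\ge cG^2-C .
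\]
At a positive maximum of $\zeta_{i+1}^2G$ we get $0\ge\zeta_{i+1}^2(cG^2-C)-CG$. Thus $\zeta_{i+1}^2G\le C$, and (i) follows by induction.

We return to the original scale and prove (ii). Let $e=\sg(x)$ and $Y=\int\eta_sK_s(x,\cdot)\sg$. By \eqref{eq:codazzi} and \eqref{eq:curv}, the nonnegative function $f=\zeta^2(1+\sg\cdot e)$ satisfies $\cL f\ge-C/t$. From \eqref{eq:mono},
\[
2-C\dl\le\int fK_s\le\Th(x,s)+Y\cdot e .
\]
Since $|Y|\le\Th(x,s)\le1+\eps_0$, it follows that $|Y-e|^2\le5\eps_0+C\dl$. The Gauss--Green formula gives $Y=c_se^s\nab T_s(\eta_s\bone_A)(x)-c_sT_s(\bone_A\nab\eta_s)(x)$. The last term is $O(\sqrt\dl)$, so (ii) holds for small $\dl$.
\end{proof}

It remains to estimate the set on which the density is large. The following proposition is the core of the paper.

\begin{prop}\label{prop:volume}
Let $k\in(0,8)$ and $\eps\in(0,1)$. For every $\Lm$-admissible triple and every $t\le t_0$,
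\[
\gm\{\ph\ge2,\ \Th(\cdot,t)\ge1+2\eps\}\le C(k,\eps,\Lm)\,t^{k/2}.
\]
\end{prop}

We need two lemmas. The first is the usual dual formulation of minimality.

\begin{lem}\label{lem:cal}
For a $\Lm$-admissible triple there are a measurable vector field $\xi$ and a measurable function $h$ on $\R^N$, with $|\xi|\le1$ and $|h|\le\Lm$, such that
\begin{equation}\label{eq:cal}
\int(\xi\cdot\nab\psi-h\psi)\,d\gm=0,\qquad \int_A(\xi\cdot\nab\psi-h\psi)\,d\gm=\int\psi\,d\nu
\end{equation}
for all $\psi\in C_c^1(\{\ph>-2\})$.
\end{lem}
\begin{proof}
Let $w=\psi_1\bone_A+\psi_2$, where $\psi_1,\psi_2$ are such test functions. By minimality and the coarea formula, the Gaussian total variation of $\bone_A+aw$ is at least $P_\gm(A)-\Lm|a|\int|w|\,d\gm$. For small $|a|$ it equals $\int(1+a\psi_1)\,d\nu+|a|\int|\bone_A\nab\psi_1+\nab\psi_2|\,d\gm$. Therefore
\[
\Bigl|\int\psi_1\,d\nu\Bigr|\le\int\bigl(|\bone_A\nab\psi_1+\nab\psi_2|+\Lm|w|\bigr)\,d\gm .
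\]
Extend the functional $(\bone_A\nab\psi_1+\nab\psi_2,w)\mapsto\int\psi_1\,d\nu$ to $L^1(\gm;\R^N)\times L^1(\gm)$ by the Hahn--Banach theorem, and represent it by $(\xi,-h)$.
\end{proof}

The second lemma treats sets whose normal lies almost in a seven-dimensional subspace. We write $x=(x',x'')\in\R^7\times\R^{N-7}$, and likewise for vector fields. A bar denotes the Gaussian average over $x''$.

\begin{lem}\label{lem:seven}
For $R\ge1$ and $\eps>0$ there is $\tau_0>0$ with the following property. Consider a sequence, whose index $j$ we suppress, of
\begin{itemize}
\item dimensions $N\ge8$ and sets $A\subset\R^N$ of locally finite perimeter, with Gaussian perimeter measure $\nu$ and inner normal $\sg$;
\item nonnegative $\eta\in C_c^1(\R^N)$, and $\xi,h$ with $|\xi|\le1$ that satisfy \eqref{eq:cal} for all $C^1$ functions $\psi$ supported in $\supp\eta$;
\item positive smooth functions $\om,\om^*$ such that $|\nab\om|\le\om^*$ and both $e^{2|x|^2}\om$ and $e^{2|x|^2}\om^*$ are log-convex.
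\end{itemize}
Suppose that
\begin{gather}
\int\om\,d\gm\ge\frac1R,\qquad\int\Bigl(h^2+\om+\om h^8+\frac{|\nab\om|^2}\om+\om^*\Bigr)d\gm\le R,\label{eq:bounds}\\
\sup\eta\le1+o(1),\qquad \sup|\nab\eta|+\int|\eta-1|\,d\gm+\int\eta|\sg''|^2\,d\nu\to0 .\label{eq:small}
\end{gather}
If $\tau_j\to\tau\in(0,\tau_0]$, then $\gm\{x\mid|x'|\le R,\ c_{\tau_j}T_{\tau_j}(\eta\nu)(x)>1+\eps\}\to0$.
\end{lem}
\begin{proof}
We may pass to subsequences.

\emph{Step 1: convergence to a cylinder.} By \eqref{eq:cal}, $\int\eta\,d\nu\le\sqrt R+o(1)$. Thus $w=\eta\bone_A$ has bounded total variation, and its variation in the variables $x''$ tends to $0$. The dimension-free Gaussian $L^1$ Poincar\'e inequality gives $\|w-\bar w\|_{L^1}\to0$, and $\bar w$ is precompact in $L^1(\R^7,\gm)$. Hence there is a set $B\subset\R^7$ such that $\bone_A-\bone_B(x')\to0$ in $L^2(\gm)$. Its Gaussian perimeter measure $\nu_B$ has mass at most $\sqrt R$.

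For $a>0$, apply the second identity in \eqref{eq:cal} to $\eta$ and the first to $\eta T_a\bone_B$. This gives
\[
\int\eta\,d\nu\le-\int\eta\,\xi\cdot\nab T_a\bone_B\,d\gm+C\|\bone_A-T_a\bone_B\|_{L^2}.
\]
Letting $j\to\infty$ and then $a\to0$, we obtain $\limsup\int\eta\,d\nu\le\nu_B(\R^7)$. On the other hand, for $a<\tau$ and large $j$,
\[
T_{\tau_j}(\eta\nu)\ge T_{\tau_j-a}(e^a|\nab T_aw|)-\sup|\nab\eta| .
\]
The right-hand side differs from $T_{\tau-a}(e^a|\nab T_a\bone_B|)$ by $o(1)$ in $L^1$. The latter function is at most $T_\tau\nu_B$, and its integral tends to $\nu_B(\R^7)$ as $a\to0$. Together with the bound on the masses, this shows that
\begin{equation}\label{eq:L1}
\|T_{\tau_j}(\eta\nu)-(T_\tau\nu_B)(x')\|_{L^1(\gm)}\to0 .
\end{equation}

\emph{Step 2: $B$ is almost minimizing.} By the logarithmic Sobolev inequality, the functions $\om$ are uniformly integrable. So are $|\nab\om|$ and $\om h$, by H\"older's inequality. The functions $e^{2|x'|^2}\bar\om$ and $e^{2|x'|^2}\overline{\om^*}$ are log-convex and bounded in $L^1_{\rm loc}$, hence locally bounded above. By uniform integrability, $\bar\om\ge1/(2R)$ at some point of a fixed ball. Convexity now shows that $\log\bar\om$ is bounded and Lipschitz on each ball, with constants that depend only on the ball and $R$. Put
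\[
Y=\overline{\eta\om\xi'},\qquad q=\overline{\eta\om h-\xi\cdot\nab(\eta\om)} .
\]
Since $\bigl(\overline{\om|h|}\bigr)^8\le\bar\om^7\,\overline{\om h^8}$, the functions $q$ are bounded in $L^8_{\rm loc}(\R^7)$. Let $\om_\infty$ be a locally uniform limit of $\bar\om$, and let $Y_\infty,q_\infty$ be weak limits of $Y,q$. Then $|Y_\infty|\le\om_\infty$.

Let $0\le\psi\in C_c^1(\R^7)$. For a $C^1$ vector field $X$ on $\R^7$ with $|X|\le\psi$, uniform integrability gives
\[
\int\eta\om\psi\,d\nu\ge\int_A\nab^*(\eta\om X)\,d\gm=\int_B\nab^*(\bar\om X)\,d\gm+o(1)=\int\bar\om\,X\cdot\sg_B\,d\nu_B+o(1).
\]
Thus $\liminf\int\eta\om\psi\,d\nu\ge\int\om_\infty\psi\,d\nu_B$. Apply \eqref{eq:cal} to $\eta\om\psi$, and use uniform integrability again to replace $A$ by $B$. We get
\[
\int(Y_\infty\cdot\nab\psi-q_\infty\psi)\,d\gm=0,\qquad \int\om_\infty\psi\,d\nu_B\le\int_B(Y_\infty\cdot\nab\psi-q_\infty\psi)\,d\gm .
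\]
By mollification of $\bone_{B'}$, the first identity implies $\int_{B'}(Y_\infty\cdot\nab\psi-q_\infty\psi)\,d\gm\le\int\om_\infty\psi\,d\nu_{B'}$ for any $B'$ of locally finite perimeter. Hence, if $\psi=1$ near $B\triangle B'$,
\[
\int\om_\infty\psi\,d\nu_B\le\int\om_\infty\psi\,d\nu_{B'}+\int_{B\triangle B'}|q_\infty|\,d\gm .
\]
Suppose that $B\triangle B'$ is compactly contained in a ball $O$ of radius $r\le1$ with center in $\{|x'|\le R+1\}$. The last term is then at most $Cr^{49/8}$. Comparison with $B$ minus a ball bounds the Euclidean perimeter $P(B;O)$ by $Cr^6$. Freezing the Lipschitz weight, we obtain
\begin{equation}\label{eq:almost}
P(B;O)\le P(B';O)+C(R)\,r^{6+1/8}.
\end{equation}

\emph{Step 3: the density of $B$.} Take any sequence of sets satisfying \eqref{eq:almost}, and rescale them at points of $\{|x'|\le R\}$ by radii tending to $0$. A subsequence converges locally, together with the perimeter measures, to a perimeter minimizer in $\R^7$ \cite{Ta}. The limit is a half-space, empty, or all of $\R^7$ \cite{Si,Gi}. Consequently, there is $r_0=r_0(R,\eps)$ such that $P(B;B(x',r))$ is at most $1+\eps/2$ times the area of a $6$-disk of radius $r$ whenever $|x'|\le R$ and $r\le r_0$. Now
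\[
c_\tau T_\tau\nu_B(x')=(2\pi v_\tau)^{-3}\int e^{-|y-\al_\tau x'|^2/(2v_\tau)}\,P(B;dy).
\]
For $|x'|\le R$, the region $|y-\al_\tau x'|<r_0$ contributes at most $1+\eps/2$. The rest contributes at most $\sqrt R$ times the supremum of $c_\tau p_\tau(x',y)$ outside that region. This is less than $\eps/4$ if $\tau\le\tau_0(R,\eps)$. The claim follows from \eqref{eq:L1}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:volume}]
Suppose that the claim is false. Then there is a sequence of $\Lm$-admissible triples and of times $t_1\to0$ such that the sets $Q=\{\ph\ge2,\ \Th(\cdot,t_1)\ge1+2\eps\}$ satisfy $\gm(Q)\ge t_1^{k/2}$. We suppress the index, and all limits are taken along this sequence. Fix $k<k_1<k_2<k_3<8$.

Let $f_t=T_t\bone_Q/\gm(Q)$, and let $(X_t)$ be the Ornstein--Uhlenbeck process with initial law $f_0\gm$. Put
\[
\Ent(t)=\int f_t\log f_t\,d\gm,\quad I(t)=\int f_t|\nab\log f_t|^2d\gm,\quad J(t)=\int f_t|\nab^2\log f_t|^2d\gm .
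\]
Then $0\le\Ent(t)\le\frac k2\log(1/t_1)$, and $\Ent'=-I$, $I'=-2I-2J$ \cite{BGL}. The function
\[
\Phi(t)=\bE\,\Th(X_0,t)=c_t\int\eta_tf_t\,d\nu
\]
is nondecreasing. By \eqref{eq:cal}, $\Phi(t)\le C(1+\sqrt{tI(t)})$.

\emph{Step 1: choice of the scale.} Let $G(r)=\Ent(r)+\frac{k_1}2\log r$, and call $r$ a record if $G(r)=\max_{(0,r]}G$. Put $\theta=(k_1-k)/(2k_1)$. We have
\[
G\le-\frac{k_1-k}2\log\frac1{t_1}\ \text{ on }(0,t_1],\qquad G(t_1^\theta)\ge-\frac{k_1-k}4\log\frac1{t_1},\qquad rG'(r)\le\frac{k_1}2 .
\]
Hence the $dr/r$-measure of the set of records in $[t_1,t_1^\theta]$ tends to infinity. At a record $G'\ge0$, so that $rI(r)\le4$ and $\Phi(r)\le C$. Fix $\Gamma>3$ with $k_2(\log(\Gamma/3)-1)>k_1\log\Gamma$. There is an increasing list of records, with successive ratios at least $\Gamma$, whose length tends to infinity. The pigeonhole principle applied to its second half gives a record $r$ with
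\[
r\to0,\qquad r/t_1\to\infty,\qquad\Phi(r)-\Phi(r/\Gamma)\to0 .
\]
There is $s\in[r/\Gamma,r/3]$ with
\begin{equation}\label{eq:J}
4s^2J(s)\le k_2 .
\end{equation}
Indeed, otherwise we would have
\[
\frac{k_1}2\log\Gamma\ge\Ent(r/\Gamma)-\Ent(r)\ge\int_{r/\Gamma}^{r/3}2(t-r/\Gamma)J(t)\,dt\ge\frac{k_2}2\bigl(\log(\Gamma/3)-1\bigr).
\]
Since $r$ is a record and $I$ decreases, we also have
\begin{equation}\label{eq:ent}
\Ent(t)-\Ent(3s)\le4\log\frac{\Gamma s}t,\qquad tI(t)\le8\log\frac{2\Gamma s}t\qquad(0<t\le3s).
\end{equation}
Let $\lambda\in(0,1/2)$ be a constant to be chosen in Step 4; the constants $C$ below do not depend on it. Put $a=\lambda^2s$. Since $\Phi(3s)-\Phi(s)\to0$, we can choose $b\in[\lambda s,2\lambda s]$ so that $\ell=s-a+b\in[s,2s]$ satisfies
\begin{equation}\label{eq:pinch}
s\,\Phi'(s+\ell)\to0 .
\end{equation}

\emph{Step 2: the seven directions.} Let $0\le t<s$ and write $\al=\al_{s-t}$, $v=v_{s-t}$. Given $X_s=z$, the vector $(X_t-\al z)/\sqrt v$ has the density $f_t(\al z+\sqrt v\,x)/f_s(z)$ with respect to $\gm(dx)$. Differentiating Mehler's formula, we find that its mean and covariance are
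\begin{equation}\label{eq:post}
\frac{\sqrt v}\al\nab\log f_s(z)\qquad\text{and}\qquad \mathrm{Id}+\frac v{\al^2}\nab^2\log f_s(z).
\end{equation}
In particular, the conditional covariance of $X_0$ is $v_s(\mathrm{Id}-W(z))$, where $W=-(e^{2s}-1)\nab^2\log f_s$. By \eqref{eq:J}, $\bE|W(X_s)|^2\le k_2+o(1)$. Hence the set $\mathcal Z=\{|W|^2\le k_3\}$ eventually satisfies $\bP(X_s\in\mathcal Z)\ge p$, for a constant $p>0$.

Let $V(z)$ be the span of eigenvectors for the seven largest eigenvalues of $W(z)$, chosen measurably, and let $\sg''$ be the component of $\sg$ orthogonal to $V(z)$. For $z\in\mathcal Z$, the eighth eigenvalue is at most $\sqrt{k_3/8}<1$. Thus, for each fixed $y$, the conditional variance of $X_0\cdot\sg(y)$ is at least $cs|\sg''(y)|^2$. By Lemma~\ref{lem:theta}, with $t=s+\ell$,
\[
\Phi'(t)\ge\frac{c_t\al_t^2}{2v_t^2}\iint f_0(x)p_t(x,y)\bigl((x-\al_ty)\cdot\sg(y)\bigr)^2\eta_t(y)\,\nu(dy)\gm(dx).
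\]
Insert $p_t(x,y)=\int p_s(x,z)p_\ell(z,y)\gm(dz)$ and integrate first in $x$. A mean square is at least the variance, and $\eta_b\le\eta_t$. Therefore \eqref{eq:pinch} gives
\begin{equation}\label{eq:tilt}
\int_{\mathcal Z}\Bigl(\sqrt{v_\ell}\int p_\ell(z,y)\,\eta_b|\sg''|^2\,\nu(dy)\Bigr)f_s(z)\,\gm(dz)\le Cs\,\Phi'(s+\ell)\to0 .
\end{equation}

\emph{Step 3: rescaling around $X_s$.} For each $z$, use the coordinate $x$ defined by $y=\al_\ell z+\sqrt{v_\ell}\,x$, with $V(z)$ as the factor $\R^7$. Let $\tilde A$ be the set $A$ in this coordinate. Then $p_\ell(z,y)\gm(dy)$ becomes $\gm(dx)$, and $\sqrt{v_\ell}\,p_\ell(z,y)\nu(dy)$ becomes the Gaussian perimeter measure $\tilde\nu$ of $\tilde A$. With $\xi,h$ from Lemma~\ref{lem:cal}, define the following functions of $x$:
\begin{gather*}
\tilde\eta=\eta_b(y),\qquad\tilde\xi=\xi(y),\qquad\tilde h=\sqrt{v_\ell}\,h(y)-\al_\ell\,\xi(y)\cdot\frac{z-\al_\ell y}{\sqrt{v_\ell}},\\
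\om=\frac{f_s(y)}{f_s(z)},\qquad\om^*=\frac{\sqrt{v_\ell}\;T_{s/2}|\nab f_{s/2}|(y)}{f_s(z)} .
\end{gather*}
Multiplying test functions by $\sqrt{v_\ell}\,p_\ell(z,\cdot)$, we see that $\tilde A,\tilde\xi,\tilde h$ satisfy \eqref{eq:cal}. We have $|\nab\om|\le\om^*$. The log-convexity required in Lemma~\ref{lem:seven} holds because $\nab^2\log T_{s/2}f\ge-s^{-1}\mathrm{Id}$ for $f\ge0$, and $v_\ell\le4s$.

Now take $z=X_s$ and let $x$ be an independent standard Gaussian vector. Then $(z,y)$ has the law of $(X_s,X_{s+\ell})$. We show that the integrals in \eqref{eq:bounds} are bounded in probability. Under any law of the form $f(y)p_\ell(z,y)\gm(dz)\gm(dy)$, the variable $\xi(y)\cdot(z-\al_\ell y)/\sqrt{v_\ell}$ is, given $y$, a centered Gaussian of variance at most one. The choice $f=f_s$ gives $\bE\int\om\tilde h^8d\gm\le C$. The law of $(X_s,X_{s+\ell})$ has relative entropy $\Ent(s)-\Ent(s+\ell)\le C$ with respect to the law with $f=f_{s+\ell}$. The entropy inequality therefore gives $\bE\int\tilde h^2d\gm\le C$. By \eqref{eq:ent},
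\[
\bE\int\om\,d\gm=1,\qquad\bE\int\frac{|\nab\om|^2}\om d\gm=v_\ell I(s)\le C,\qquad\bE\int\om^*d\gm\le\sqrt{v_\ell I(s/2)}\le C .
\]
Moreover, $\int\om\,d\gm=f_{s+\ell}(z)/f_s(z)$, and $\log f_{s+\ell}\ge T_{\ell/2}\log f_{s+\ell/2}$ by Jensen's inequality. Thus
\[
\bE\log\int\om\,d\gm\ge\Ent(s+\ell/2)-\Ent(s)\ge-C .
\]
The positive part of this logarithm has mean at most one, so the negative part has mean at most $C$.

Next, $\sup\tilde\eta\le e^{C_0b}\to1$ and $\sup|\nab\tilde\eta|\to0$. We have $\ph(X_0)\ge2$, and $\ph(X_{s+\ell})-\ph(X_0)\to0$ in $L^2$ by It\^o's formula. Hence
\begin{equation}\label{eq:cut}
\bE\int|\tilde\eta-1|\,d\gm\to0 .
\end{equation}

Finally, put $x_*=(X_a-\al_{s-a}X_s)/\sqrt{v_{s-a}}$. By \eqref{eq:post}, its component $x_*'$ in $V(X_s)$ satisfies
\[
\bE|x_*'|^2\le7+Cs\sqrt{J(s)}+CsI(s)\le C .
\]
We can therefore fix $R$, \emph{independently of $\lambda$}, so that \eqref{eq:bounds} and $|x_*'|\le R$ hold with probability at least $1-p/4$.

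\emph{Step 4: the contradiction.} Define $\tau$ by $v_\tau=v_b/v_\ell$. Since $\ell=(s-a)+b$, we have $y-\al_bX_a=\sqrt{v_\ell}\,(x-\al_\tau x_*)$, and therefore
\begin{equation}\label{eq:same}
\Th(X_a,b)=c_\tau T_\tau(\tilde\eta\tilde\nu)(x_*).
\end{equation}
Along a subsequence, $v_\tau$ converges to a number in $[\lambda/2,2\lambda]$. Eventually $b/2\ge t_1$, so that $\zeta_{b,\eps}(X_0)=0$. By Lemma~\ref{lem:theta} and \eqref{eq:ent},
\begin{align*}
\bP(\Th(X_a,b)\le1+\eps)\le\bE\,\zeta_{b,\eps}(X_a)&=-\int_0^a\!\!\int\nab\zeta_{b,\eps}\cdot\nab f_t\,d\gm\,dt\\
&\le\frac C{\sqrt b}\int_0^a\sqrt{I(t)}\,dt\le C\sqrt{\lambda\log(1/\lambda)} .
\end{align*}
Fix $\lambda$ so small that this is at most $p/4$ and that $\lim\tau\le\tau_0(R,\eps)$.

With probability at least $p/2$, we now have simultaneously $X_s\in\mathcal Z$, \eqref{eq:bounds}, $|x_*'|\le R$ and $\Th(X_a,b)>1+\eps$. The conditional probability of this event given $X_s=z$ is at least $p/4$ for $z$ in a set of probability at least $p/4$. The conditional law of $x_*$ has a relative entropy with respect to $\gm$ whose mean is $\Ent(a)-\Ent(s)\le4\log(\Gamma/\lambda^2)$. By Markov's inequality, \eqref{eq:tilt} and \eqref{eq:cut}, we can choose $z$ in this set so that this relative entropy stays bounded and \eqref{eq:small} holds.

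For these $z$, Lemma~\ref{lem:seven} shows that the set $\{|x'|\le R,\ c_\tau T_\tau(\tilde\eta\tilde\nu)>1+\eps\}$ has $\gm$-measure tending to $0$. By \eqref{eq:same}, it has probability at least $p/4$ under a law of bounded entropy relative to $\gm$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:finite}]
We may assume that $r$ is small. Put $t=\Gamma r^2$, where $\Gamma\ge C_1^2$ is large. If $x$ belongs to the set in question, Proposition~\ref{prop:eps} shows that $\Th(y,t)>1+\eps_0$ for some $y\in B(x,r)$. By \eqref{eq:harnack}, $\Th(x,2t)\ge(1+\eps_0)e^{-1/\Gamma}\ge1+\eps_0/2$. Now apply Proposition~\ref{prop:volume}.
\end{proof}

We turn to the Wiener space. Let $A$ be as in Theorem~\ref{th:main}, and let $O$ be a ball of center $z_0$ and radius $r_0$ in which $A$ is minimizing. Functions and sets on $F_m$ are identified with their pullbacks by $\pi_m$.

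Let $\psi(z)=(5-9\|z-z_0\|/r_0)\vee(-4)$. This function is Lipschitz and is constant outside $O$, so $T_\tau\psi\to\psi$ uniformly as $\tau\to0$. Fix $\tau>0$ such that $\ph=T_\tau\psi$ satisfies $|\ph-\psi|<1$. Then $\ph<-3$ outside $O$, and $U=\{\ph>3\}$ is an open neighborhood of $z_0$. Since $\psi$ is bounded, $|\nab\ph|$ and $|\nab^2\ph|$ are bounded. So is $L\ph=\de_\tau T_\tau\psi$. Indeed, the $\tau$-derivative of $\psi(\al_\tau z+\sqrt{v_\tau}\,y)$ vanishes unless the argument lies in $\overline O$, in which case it is at most $C(\|z\|+\|y\|)\le C(1+\|y\|)$ in absolute value.

\begin{lem}\label{lem:approx}
There are $\Lm\ge1$ and $\Lm$-admissible triples $(A_j,g_j,\ph_j)$ on spaces $F_{m_j}$ such that $\sup_j\|\nab^ig_j\|_\infty<\infty$ for each $i$, and such that the functions $w_j=|\bone_{A_j}-\bone_A|+|\ph_j-\ph|$ satisfy $\sum_j\int w_j^2\,d\mu<\infty$.
\end{lem}
\begin{proof}
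Denote the conditional expectation given $\pi_m$ by a superscript $(m)$. It commutes with $T_t$ and $L$ and does not increase the bounds on the derivatives. By dominated convergence, $\{\ph^{(m)}\ge-1\}$ is compact in $F_m$.

Fix $j$. Choose a smooth compactly supported function $h$ on some $F_{m_0}$ with $\|h-(1-2\bone_A)\|_{L^1}<2^{-j}$. Then choose $\beta>0$ so small that $\beta|Lh|\le1$ and $\beta|\nab^ih|\le1$ for $0\le i\le j+2$. Take $R_m\to\infty$ with $R_m\|\bone_A^{(m)}-\bone_A\|_{L^1}\to0$. For large $m$, let $B_m\subset F_m$ minimize
\[
\cE_m(B)=\cE(B)+\beta\int_Bh\,d\mu+R_m\,\mu\bigl((B\triangle A)\cap\{\ph^{(m)}\le-2\}\bigr).
\]
A minimizer exists by compactness in finite dimensions. The triple $(B_m,g^{(m)}-\beta h,\ph^{(m)})$ is $\Lm$-admissible, with $\Lm$ independent of $m$ and $j$. By the coarea formula,
\[
\cE_m(B_m)\le\int_0^1\cE_m(\{\bone_A^{(m)}>s\})\,ds\le\cE(A)+\beta\int_Ah\,d\mu+o(1).
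\]
Along a subsequence, $\bone_{B_m}$ converges weakly in $L^2$ to a function $w$ with values in $[0,1]$. Since $R_m\to\infty$, we have $w=\bone_A$ a.e.\ outside $O$. The coarea formula and the minimality of $A$ give $V_E(w)-\int gw\,d\mu\ge\cE(A)$. By lower semicontinuity, it follows that $\int h(w-\bone_A)\,d\mu\le0$. Therefore
\[
\lim_m\mu(B_m\triangle A)=\int(1-2\bone_A)(w-\bone_A)\,d\mu<2^{-j}.
\]
It suffices to take a large $m$ from the subsequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $M_j,\sg_j,\eta_{j,t},\Th_j$ be associated with the triples of Lemma~\ref{lem:approx}, and define $\eta_t$ on $E$ from $\ph$ by the same formula as before. Almost every $z_*\in E$ has the following properties:
\begin{itemize}
\item on $z_*+H_0$ we have $w_j\to0$, $d_A=d_A^0$ and $d_{E\setminus A}=d^0_{E\setminus A}$;
\item $T_s(w_j^2)(z_*)\to0$ for every rational $s>0$.
\end{itemize}
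Choose a $\sg$-compact set of full measure consisting of such points, and let $E_0$ be its sum with $H$. This is an $H$-invariant Borel set, since closed balls of $H$ are compact in $E$.

Consider $z_*+H$ with the metric of $H$. On it, $d_A$ is the distance to $A\cap(z_*+H_0)$, truncated at $1$, and similarly for $d_{E\setminus A}$. In particular, $A_+$ and $A_-$ are disjoint in $E_0$. The equi-Lipschitz functions $\ph_j$ converge to $\ph$ on $z_*+H$. For bounded Borel $f$, the Cameron--Martin formula and the Cauchy--Schwarz inequality give
\[
\sup_{|h|\le R}|\nab T_sf(z_*+h)|\le C(s,R)\,T_s(f^2)(z_*)^{1/2}.
\]
Hence, for rational $s\le t_0$, the maps $G_{j,s}=c_se^s\nab T_s(\eta_{j,s}\bone_{A_j})$ converge uniformly on bounded subsets of $z_*+H$ to the continuous $H$-valued map $G_s=c_se^s\nab T_s(\eta_s\bone_A)$.

Define the Borel set
\[
\Sigma_U=(U\setminus E_0)\cup\bigl\{z\in U\bigm|\liminf_j\Th_j(z,t)\ge1+\eps_0/2\text{ for all rational }t\in(0,t_0]\bigr\}.
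\]
Cover $\Om$ by countably many such neighborhoods $U$, and let $\Sigma$ be the union of the sets $\Sigma_U$.

(i) Let $z\in(U\cap\de_HA)\setminus\Sigma_U$, say $z\in z_*+H$. There are a rational $t\le t_0/2$ and a subsequence along which $\Th_j(z,2t)<1+\eps_0/2$. By \eqref{eq:harnack}, there is $r>0$ such that $\Th_j(\cdot,t)\le1+\eps_0$ and $\ph_j\ge2$ on the ball $\mathcal B=\{z+h\mid|h|<4r\}$ for large $j$ in this subsequence. Proposition~\ref{prop:eps} shows that $M_j\cap\mathcal B$ is smooth, with bounds on each $|D^i\sg_j|$ that are uniform in $j$. Put $s=\dl t$. After decreasing $r$, part (ii) of that proposition and the convergence of $G_{j,s}$ give $|\sg_j-G_s(z)|\le1/4$ on $M_j\cap\mathcal B$ for large $j$.

Since $z\in\de_HA$, every $H$-ball around $z$ contains a point of $z_*+H_0$ in $A$ and one outside $A$. For large $j$, these points lie in $A_j$ and outside $A_j$, respectively. Hence the $H$-distance from $z$ to $M_j$ tends to $0$. In particular, $M_j\cap\mathcal B$ is nonempty, and $e=G_s(z)/|G_s(z)|$ satisfies $|\sg_j-e|\le1/2$ on it.

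Thus a segment in $\mathcal B$ with direction $h+ae$, where $h\perp e$ and $a>\frac23|h|$, can cross $M_j$ only transversally and only into $A_j$. It follows that, in the cylinder of Definition~\ref{def:regular}, $A_j$ is the region above the graph of a smooth function $u_j$ with $|\nab u_j|\le2/3$ and $u_j(0)\to0$. We have $\nab u_j=e-\sg_j/\langle\sg_j,e\rangle$, evaluated on the graph. Repeated differentiation bounds each $|\nab^iu_j|$ uniformly in $j$.

A subsequence of $u_j$ converges pointwise to a function $u$. The restrictions of $u$ to finite-dimensional affine subspaces are smooth and obey the same bounds. By Taylor's formula, $u$ is therefore $C^\infty$ in the Fr\'echet sense, with bounded Hilbert--Schmidt derivatives. In the cylinder, the points of $z_*+H_0$ strictly above the graph of $u$ belong to $A$, and those strictly below do not. The above description of $d_A$ and $d_{E\setminus A}$ now shows that $z$ is regular.

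(ii) Let $r$ be small, and take a rational $t\in[\Gamma r^2,2\Gamma r^2]$, where $\Gamma$ is a large constant. If $z\in\Sigma_U\cap E_0$ and $|h|\le r$, then \eqref{eq:harnack} shows that $z+h$ belongs to the Borel set
\[
\liminf_j\,\{\ph_j\ge2,\ \Th_j(\cdot,2t)\ge1+\eps_0/4\}.
\]
By Proposition~\ref{prop:volume} and Fatou's lemma, this set has measure $O(r^{k'})$ for every $k'<8$. The set $E\setminus E_0$ is null and $H$-invariant, and $\Sigma_U$ contains all nonregular points of $U\cap\de_HA$. This proves the second assertion.

Let $k<k'$ and fix $m>k$. Multiply the estimate by $r^{-k}$, sum over $r=2^{-i}$, and use Fubini's theorem. For almost every section of $\Sigma_U$, the $r$-neighborhood in $F_m$ of each bounded part then has Lebesgue measure $o(r^k)$. That part is covered by $o(r^{k-m})$ balls of radius $2r$, so it is $\cH^{m-k}$-null. Hence $\rho^k(\Sigma)=0$, and also $\mu(\Sigma)=0$.

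(iii) Let $\mathcal R=(\Om\cap\de_HA)\setminus\Sigma$, and let $z\in\mathcal R$ have inner normal $\mathbf n$. For all large $m$ we have $\pi_m\mathbf n\ne0$. Near $z$, the set $\de_HA\cap(z+F_m)$ is then a smooth hypersurface separating $A_+$ from $A_-$, with inner normal $\pi_m\mathbf n/|\pi_m\mathbf n|$. The Lebesgue density theorem and Fubini's theorem give $\mu(\mathcal R)=0$. Since $A_+\subset A$ and $A_-\subset E\setminus A$ up to null sets, $A'=(A_+\cap\Om)\cup(A\setminus\Om)$ is a Borel version of $A$.

The sets $A_\pm$ are open along $H$, and are disjoint on $z+H$ for every $z\in\Om\setminus\Sigma$. Therefore
\[
\mathcal R\subset\Om\cap\de_\star A'\subset\mathcal R\cup\Sigma .
\]
By \eqref{eq:hino} and (ii), $\|A\|_E=\rho^1|_{\de_HA}$ in $\Om$. Finally, \cite[Propositions~3.4--3.6]{Hi} show that, for $\|A\|_E$-a.e.\ $z$ with $\pi_m\sg_A(z)\ne0$, the inner normal of the section of $A'$ at $z$ is $\pi_m\sg_A(z)/|\pi_m\sg_A(z)|$. Letting $m\to\infty$ gives $\sg_A(z)=\mathbf n$.
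\end{proof}

\section{Concluding remarks}
\subsection{Remarks on the Plateau problem}
Let $\Om\subset E$ be open and let $A_0$ be a Borel set of finite perimeter. The functions $w\colon E\to[0,1]$ that equal $\bone_{A_0}$ outside $\Om$ form a weakly compact subset of $L^2$, so $V_E(w)-\int gw\,d\mu$ attains its minimum on it. By the coarea formula, for almost every $s\in(0,1)$ the level set $\{w>s\}$ of a minimizer minimizes $\cE$ among the sets that agree with $A_0$ outside $\Om$. Thus the Plateau problem on the Wiener space always has a solution. Theorem~\ref{th:main} applies to every solution, with no further assumption on $\Om$ or $A_0$.

\subsection{Remarks on the singular set}
The Simons cone is also a local minimizer for the Gaussian perimeter near its vertex. We check this by the method of sub-calibrations of De Philippis and Paolini \cite{DP}.

\begin{prop}\label{prop:sharp}
Let $Q=l_1^2+\dots+l_4^2-l_5^2-\dots-l_8^2$. Then $A=\{Q<0\}$ is a local minimizer of $V_E$ in $\Om=\{|\pi_8z|<1/7\}$. Its set of nonregular boundary points is $\tilde F_8$, and $\rho^8(\tilde F_8)>0$.
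\end{prop}
\begin{proof}
On $F_8\setminus\{0\}$, put $X=\nab Q+\frac32Qx/|x|^2$, $\xi=X/|X|$ and $w=Q^2/|x|^4\in[0,1]$. A computation gives $|X|^2=(4+\frac{33}4w)|x|^2$ and
\[
\dv\xi-x\cdot\xi=\frac Q{|X|^3}\Bigl(1+\frac{825}8w-\frac72|X|^2\Bigr).
\]
For $|x|<1/7$ this has the sign of $Q$, and $\xi$ is the outer normal on $\{Q=0\}$. If $B\subset F_8$ differs from $A$ on a compact subset of this ball, the Gauss--Green formula gives
\[
P_\gm(A)-P_\gm(B)\le\int(\bone_A-\bone_B)(\dv\xi-x\cdot\xi)\,d\gm\le0 .
\]
For $B\subset E$, the average of the perimeters of the sections along $F_8$ is at most $V_E(B)$ \cite[Proposition~3.2]{Hi}, with equality for the cylinder $A$. This proves the minimality. Here $A_+=\{Q<0\}$ and $A_-=\{Q>0\}$, and the remaining assertions follow from the definitions.
\end{proof}

Our argument needs the strict inequality $k<8$, and the curvature estimate differentiates $g$. We therefore leave two questions open.

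\begin{problem}
Does Theorem~\ref{th:finite} hold for $k=8$, as the result of \cite{NV} suggests? Is $\rho^8$ locally finite on the singular set?
\end{problem}
\begin{problem}
Does Theorem~\ref{th:main} hold, with $C^{1,\al}$ in place of $C^\infty$, when $g$ is only bounded and measurable?
\end{problem}

\end{document}
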